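\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\def\C{\mathbf{C}}\def\R{\mathbf{R}}\def\Q{\mathbf{Q}}\def\Z{\mathbf{Z}}
\def\P{\mathbb{P}}\def\O{\mathcal{O}}\def\K{\mathbf{K}}
\def\eps{\varepsilon}\def\da{\dashrightarrow}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\trdeg}{trdeg}
\numberwithin{equation}{section}

\begin{document}

\title[Well ordered sets of dynamical degrees]
{Well ordered sets of dynamical degrees in dimension three and higher}
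\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the first dynamical degrees of all dominant rational self-maps of complex projective threefolds form a well ordered set. Hence so do all dynamical degrees of birational transformations of threefolds. In every dimension, the first dynamical degrees of automorphisms, of rational self-maps of non-uniruled varieties, and of maps with $\lambda_2<\lambda_1^2$ are well ordered too. These results come from a bound, valid in any dimension, for the degree of a primitive map in its conjugacy class.
\end{abstract}

\maketitle

\section{Introduction}

Blanc and Cantat proved that there is no strictly decreasing sequence of dynamical degrees of birational transformations of projective surfaces \cite{BC}. The reason is that a Cremona transformation of the plane with dynamical degree $\lambda>1$ is conjugate to one whose degree is bounded in terms of $\lambda$. Their proof uses the algebraically stable models of Diller and Favre \cite{DiF}, an infinite dimensional hyperbolic space, and the method of Noether and Castelnuovo. None of these tools is available in dimension three, where birational maps can even have transcendental dynamical degrees \cite{BDJK}. We show that the phenomenon persists nevertheless, and that it does not require the maps to be invertible.

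\subsection{Dynamical degrees}
We work over $\C$. By the Lefschetz principle, Theorems~A and~B hold over all fields of characteristic zero. Let $X$ be an irreducible projective variety of dimension $n$, let $H$ be an ample divisor, and let $f\colon X\da X$ be a dominant rational map. The {\bf dynamical degrees}
\[
\lambda_p(f)=\lim_{k\to\infty}\big((f^{k*}H)^p\cdot H^{n-p}\big)^{1/k},\qquad 0\le p\le n,
\]
are birational invariants, and they form a log-concave sequence \cite{DS,Dang,Truong}. We write $\lambda(f)=\lambda_1(f)$. A subset of $\R$ is {\bf well ordered} if it contains no strictly decreasing infinite sequence.

\subsection{From surfaces to threefolds and beyond}

\begin{thmA}
The set of numbers $\lambda(f)$, where $f$ runs over all dominant rational self-maps of all projective varieties of dimension at most $3$, is well ordered. In particular, the set of all dynamical degrees of all birational transformations of threefolds is well ordered.
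\end{thmA}

The second sentence follows from the first, because $\lambda_2(f)=\lambda(f^{-1})$ for a birational map of a threefold. Thus each dynamical degree of an element of $\mathsf{Bir}(\P^3)$, algebraic or not, is followed by an interval containing no other one.

\begin{thmB}
Let $n$ be any positive integer. The set of numbers $\lambda(f)$ is well ordered when $f$ runs over
\begin{enumerate}
\item[(a)] all automorphisms of projective varieties of dimension $n$;
\item[(b)] all dominant rational self-maps of non-uniruled varieties of dimension $n$;
\item[(c)] all dominant rational self-maps in dimension $n$ with $\lambda_2(f)<\lambda_1(f)^2$.
\end{enumerate}
\end{thmB}

No bound is imposed on the degree of $f$, on the Picard number, or on the geometry of the variety.

\subsection{Models of bounded degree}
The map $f$ is {\bf primitive} if it preserves no rational fibration $X\da B$ with $0<\dim B<n$. A {\bf boundary} for $f$ is a reduced divisor $Z$, possibly zero, on a smooth projective model of $X$, such that $f$ maps each prime divisor not in $Z$ onto a prime divisor not in $Z$. We denote by $\langle Z\rangle$ the span of the components of $Z$ in the N\'eron--Severi space $N^1(X)$, and we write $D\le D'$ when $D'-D$ is pseudo-effective.

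\begin{eg}
An automorphism of a smooth projective variety has the boundary $0$. For a polynomial automorphism of $\C^n$, the hyperplane at infinity is a boundary, and it is big. A map has no boundary if and only if, on every smooth model, infinitely many hypersurfaces are contracted by some iterate.
\end{eg}

\begin{thmC}
Given $n\ge2$ and $\Lambda>1$, there is an integer $N$ with the following property. Every primitive map $f$ in dimension $n$ with $1<\lambda(f)\le\Lambda$ satisfies one of the next two assertions.
\begin{enumerate}
\item For every $c>\lambda(f)$ there is a birational model $X'\subset\P^N$ of degree at most $N$, whose hyperplane class $H$ satisfies $f^{k*}H\le Nc^kH$ for all $k\geq 0$.
\item On some smooth model $X$, the map $f$ has a boundary $Z$ such that $\dim N^1(X)/\langle Z\rangle\le N$. Moreover, no boundary of $f$ is big.
\end{enumerate}
\end{thmC}

Assertion (1) is the analogue of the degree bound of Blanc and Cantat. The second alternative cannot be omitted: consider multiplication by $2$ on simple abelian varieties with polarizations of large degree. When (1) holds, we control all dynamical degrees.

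\begin{cor}\label{cor:allp}
Fix $n$ and $p$. The set of numbers $\lambda_p(f)$ is well ordered when $f$ runs over the primitive maps in dimension $n$ that have no boundary, and over the primitive dominant endomorphisms of affine varieties of dimension $n$.
\end{cor}

Recall that $\lambda_2$ can be transcendental for polynomial maps of $\C^3$ \cite{Shao}.

\begin{rem}\label{rem:open}
We do not prove that the first dynamical degrees of {\sl all} maps are well ordered when $n\ge4$. The proof leaves exactly one case open: primitive twisted maps (see \S~\ref{par:twisted}) of some dimension $m\ge 4$ that satisfy Assertion (2) of Theorem~C, $\lambda_2=\lambda_1^2$, and $\lambda_{m-1}<\lambda_1^{m-1}$. Nor do we treat positive characteristic, or $\lambda_2$ for arbitrary non-invertible maps of threefolds.
\end{rem}

\subsection{Picard numbers}
The main step towards Theorem~C involves no dynamics. Here $\eps(L;x)$ is the moving Seshadri constant (see \S~\ref{par:seshadri}).

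\begin{thmD}
Given $n\ge2$ and $V>0$, there is an integer $N_0$ with the following property. Let $X$ be a smooth projective variety of dimension $n$, and let $L$ be a $\Q$-divisor with $K_X\le L$, $\vol(L)\le V$, and $\eps(L;x)>1$ for some point $x$. Then
\begin{enumerate}
\item there is a reduced divisor $Z_0\le N_0L$ with $\dim N^1(X)/\langle Z_0\rangle\le N_0$;
\item every invertible subsheaf $\mathcal F\subset\Omega_X^p$ satisfies $\mathcal F\le N_0L$.
\end{enumerate}
\end{thmD}

No bound on the denominators of $L$ is assumed, so $X$ need not lie in a bounded family. We use neither the minimal model program nor the abundance conjecture.

\subsection{Earlier work}
The closest results are those of Blanc and Cantat, refined by Bot \cite{Bot}, and a theorem of Xie \cite{Xie}: dynamical degrees are lower semi-continuous, hence well ordered, in any one algebraic family of maps. Xie asks whether there is a gap above $1$ that depends only on the dimension. Theorems~A and~B give such a gap for the maps they cover.

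Several ideas below are borrowed.
\begin{itemize}
\item Twisted maps are studied by Abboud and Xie \cite{AX}.
\item Section~\ref{par:noncollapse} rests on the differentiation lemma of Ein, K\"uchle and Lazarsfeld \cite{EKL}. For fibrations produced by small Seshadri constants, see \cite{HK,AI}.
\item Xu \cite{Xu} announces a bound for the Picard numbers of smooth varieties with numerically trivial canonical class. He compares two pairings of a tensor of primitive classes, using jets along the diagonal. We take this idea from him for Theorem~D, but use none of his results.
\item The argument with logarithmic forms in \S~\ref{par:krasnov} goes back to Krasnov and Jouanolou \cite{Kr,Jou}.
\item Section~\ref{par:nonresonant} adapts the eigenvaluation method of Dang and Favre \cite{DF} (see also \cite{BFJ,AX}), and \S~\ref{par:resonant} is a variant of the recursive inequalities of \cite{Xie}.
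\end{itemize}

\subsection{Organization of the paper}
Section~\ref{sec:twisted} reduces the problem to primitive twisted maps. Section~\ref{sec:seshadri} attaches to such a map an almost invariant divisor that satisfies the hypotheses of Theorem~D. This theorem is proved in Section~\ref{sec:picard}, and Theorem~C in Section~\ref{sec:bounded}. Section~\ref{sec:boundary} shows that the second alternative of Theorem~C yields only finitely many dynamical degrees in the cases we need. Section~\ref{sec:dcc} treats the first alternative and concludes.

\section{Twisted maps, fibrations and boundaries}\label{sec:twisted}

\subsection{Divisors}
Divisors have rational coefficients. Unless they are embedded in $\P^N$, models are smooth and projective. A {\bf b-divisor} is a divisor $D$ on some model, identified with its pull-backs to higher models. Its {\bf trace} $D_X$ on a model $X$ is obtained by push-forward. Traces preserve the relation $\le$. If $M$ is nef, then $M\le M_X$ by the negativity lemma. If $P$ and $Q$ are nef and $P$ is big, {\bf Siu's inequality} \cite[Theorem~2.2.15]{Laz} reads
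\begin{equation}\label{eq:siu}
Q\le n\,\frac{Q\cdot P^{n-1}}{P^n}\,P .
\end{equation}
For a non-constant rational function $\varphi$, we denote by $M_\varphi$ the base point free b-divisor $\varphi^*(\infty)$.

\subsection{Twisted maps}\label{par:twisted}
A {\bf twisted map} $f$ of $X$ is an endomorphism $f^*$ of the field $\C(X)$ that restricts to an automorphism $\sigma$ of $\C$. It is a dominant rational self-map of the scheme $X$, and it becomes $\C$-linear once the source is replaced by a conjugate variety. Conjugation preserves intersection numbers, positivity, and canonical divisors. Therefore $f^*$ acts on b-divisors, preserves $\le$, and satisfies the ramification formula. The dynamical degrees are defined as before and have the same basic properties \cite[Theorem~A]{AX}. The topological degree $\lambda_n(f)$ is an integer, and it is at most $\lambda(f)^n$.

For a big b-divisor $H$, set $\|f\|=\inf\{c\mid f^*H\le cH\}$. By \eqref{eq:siu}, $\lambda(f)=\lim\|f^k\|^{1/k}$. Hence, for a rational number $c>\lambda(f)$ and $k_0$ large,
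\begin{equation}\label{eq:resolvent}
A=\sum_{k=0}^{k_0-1}c^{-k}f^{k*}H\quad\text{is big and satisfies}\quad f^*A\le cA .
\end{equation}

\subsection{Fibrations}
A twisted map is primitive if no subfield $F_0\supset\C$ of $\C(X)$ with $0<\trdeg F_0<n$ satisfies $f^*F_0\subset F_0$. If $f$ is primitive and $\varphi$ is not constant, then
\begin{equation}\label{eq:indep}
\varphi,\ f^*\varphi,\ \dots,\ f^{(n-1)*}\varphi\quad\text{are algebraically independent.}
\end{equation}
Otherwise all the $f^{k*}\varphi$ would generate such a subfield.

Suppose that $f$ is not primitive. We may take $F_0$ algebraically closed in $\C(X)$, and realize it by a morphism $\pi\colon X\to B$. Then $f$ induces a twisted map $g$ of $B$. Extend $g^*$ to an automorphism of $\overline{F_0}$. This field is isomorphic to $\C$, so we also get a twisted map $h$ of the geometric generic fibre. The next lemma is part of the product formula \cite{DN,Dang,Truong,AX}.

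\begin{lem}\label{lem:product}
We have $\lambda(f)=\max(\lambda(g),\lambda(h))$. Moreover, $\lambda_2(g)$ and $\lambda_2(h)$, when defined, are at most $\lambda_2(f)$.
\end{lem}

\begin{proof}
Take ample divisors $H$ on $X$ and $A$ on $B$ with $\pi^*A\le H$. Replacing suitable factors $H$ by $\pi^*A$ in $(f^{k*}H)^p\cdot H^{n-p}$ gives $\lambda_p(g),\lambda_p(h)\le\lambda_p(f)$. Now let $c>\max(\lambda(g),\lambda(h))$ and let $k$ be large. Then $g^{k*}A\le c^kA$, and $c^kH-f^{k*}H$ is big on the generic fibre. So $f^{k*}H\le c^kH+s\pi^*A$ for some $s$. By induction, $f^{jk*}H\le c^{jk}H+jsc^{(j-1)k}\pi^*A$, and $\lambda(f)\le c$.
\end{proof}

Say that a twisted map is of {\bf type (a)} if it is birationally conjugate to a twisted automorphism of a projective variety. Say that it is of {\bf type (b)} if it is a factor of a twisted map of a non-uniruled variety, of any dimension.

\begin{lem}\label{lem:reduction}
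For every twisted map $f$ in dimension $n$, there is a primitive twisted map $f_0$ in dimension at most $n$ with $\lambda(f_0)=\lambda(f)$. If $f$ is of type (a) or (b), we can choose $f_0$ of the same type. If $\lambda_2(f)<\lambda(f)^2$, then $f_0$ has the same property or has dimension one.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:product} and induction, we need only check that $g$ and $h$ inherit the type of $f$.

For type (a), let $f$ be an automorphism of $X$. The generic fibre of the fibration defines a point of the Hilbert scheme of $X$; take its closure for $B$. Then $f$ preserves $B$ and the component of the universal family that is birational to $X$. So $g$ and $h$ are twisted automorphisms.

For type (b), let $f$ be a factor of a map of a non-uniruled variety $X'$. Then so is $g$. The generic fibre of the Stein factorization of $X'\da B$ is not uniruled, and $h$ is a factor of the map induced on it.
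\end{proof}

\subsection{Boundaries}\label{par:boundaries}
Let $Z$ be a boundary for a twisted map $f$ on a model $X$. On a higher model $Y$, the union $Z_Y$ of the strict transform of $Z$ and of all exceptional divisors is again a boundary. It is big if and only if $Z$ is big.

A b-divisor is {\bf at the boundary} if its trace on $X$ is supported on $Z$. By definition of a boundary, $f^*$ preserves this property. The trace identifies $N^1(X)/\langle Z\rangle$ with the quotient of the space of classes of b-divisors by those at the boundary. So $f^*$ induces an endomorphism of $N^1(X)/\langle Z\rangle$. It preserves a lattice, and its $k$-th power is induced by $f^{k*}$.

\section{Seshadri constants}\label{sec:seshadri}

\subsection{Moving Seshadri constants}\label{par:seshadri}
Let $D$ be a divisor on a smooth projective variety $X$ of dimension $n$. Then $\eps(D;x)$ is the supremum of the ratios $j/m$ such that $|mD|$ separates $j$-jets at $x$, or $0$ if there is none. We use the following facts from \cite[\S6]{ELMNP}.
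\begin{itemize}
\item The function $D\mapsto\eps(D;x)$ is numerical and continuous. For ample $D$ it is the usual Seshadri constant.
\item It does not decrease if we add an effective divisor that avoids $x$.
\item If $D$ is integral and $\eps(D;x)>n+1$, then $|K_X+D|$ separates $1$-jets at $x$.
\end{itemize}
If $|mD|$ separates $j$-jets at $x$, the sections that vanish to order $j$ at $x$ have no other base point near $x$.

\subsection{Primitive maps have large Seshadri constants}\label{par:noncollapse}

\begin{pro}\label{pro:noncollapse}
Let $f$ be a primitive twisted map of $X$, and let $\alpha$ be an ample divisor with $f^*\alpha\le c_0\alpha$, where $c_0\ge1$. At a very general point $x$,
\[
\eps(\alpha;x)\ge(2c_0+2)^{1-n}(\alpha^n)^{1/n}.
\]
\end{pro}

\begin{proof}
Fix a rational number $c\in\,]c_0,c_0+1]$ and an algebraically closed field $\Omega$ of infinite transcendence degree over $\C$. A {\sl point} is an embedding $x\colon\C(X)\to\Omega$ that maps $\C$ onto $\C$. Let $\bar x$ be the algebraic closure of its image, and set $fx=x\circ f^*$. A {\sl pair} $(x,y)$ consists of two points that agree on $\C$. It gives two elements of $X(\Omega)$, each generic over $\C$. Define
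\[
\dist(x,y)=\sup\{\mult_xD\mid D\ge0\text{ on }X_\Omega,\ D\sim_\Q\alpha,\ y\notin D\}.
\]
The automorphisms of $\Omega$ that preserve $\C$ act transitively on points and preserve $\dist$.

\smallskip\noindent{\bf Step 1.--} {\sl We have $\dist(x,z)\le\dist(x,y)+\dist(y,z)$.}

Let $V_a(x)\subset H^0(m\alpha)\otimes\Omega$ be the space of sections that vanish to order at least $a$ at $x$. A derivation $\partial$ of $\Omega$ over $\C$ acts on coefficients. In local coordinates defined over $\C$, the chain rule reads
\[
\partial(u(x))=(\partial u)(x)+\sum_i\partial(x_i)\,(\partial_iu)(x).
\]
Hence $\partial V_a(x)\subset V_{a-1}(x)$.

Let $a>m\dist(x,y)$, so that $V_a(x)\subset V_1(y)$. We claim that $V_{a+j}(x)\subset V_{j+1}(y)$. Take $s\in V_{a+j}(x)$. By induction, $s$ and all the $\partial s$ lie in $V_j(y)$. Apply the chain rule at $y$ to the derivatives $u$ of $s$ of order $j-1$. Since $y$ is generic, the $\partial(y_i)$ are arbitrary, so the derivatives of $s$ of order $j$ vanish at $y$. This proves the claim. Thus $\mult_yD\ge\mult_xD-\dist(x,y)$ for every effective $D\sim_\Q\alpha$, and Step~1 follows.

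\smallskip\noindent{\bf Step 2.--} {\sl We have $\dist(fx,fy)\le c\dist(x,y)$.}

Write $c\alpha\sim_\Q f^*\alpha+G$, with $G$ effective and defined over $\C$. If $D\sim_\Q\alpha$ avoids $fy$, then $(f^*D+G)/c$ avoids $y$, and its multiplicity at $x$ is $\mult_{fx}(D)/c$.

\smallskip\noindent{\bf Step 3.--} Let $\delta(t)$ be the maximum of $\trdeg(y/\bar x)$ over the pairs with $\dist(x,y)\le t$. This is a non-decreasing function of $t$.

Let $\eps$ be the Seshadri constant at a very general point, and let $t>\eps$. There is a curve $C$ through $x$, defined over $\bar x$, with $\alpha\cdot C<t\mult_xC$. Its generic point $y$ satisfies $\dist(x,y)\le t$. So $\delta(t)\ge1$.

Let $t<(\alpha^n)^{1/n}$. A dimension count gives $D\sim_\Q\alpha$, defined over $\bar x$, with $\mult_xD>t$. It avoids every $y$ with $\trdeg(y/\bar x)=n$. So $\delta(t)\le n-1$.

If the proposition fails, there is therefore a $t$ with $1\le\delta(t)=\delta(2ct)=e\le n-1$.

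\smallskip\noindent{\bf Step 4.--} Call a pair $(x,y)$ {\sl short} if $\dist(x,y)\le ct$ and $\trdeg(y/\bar x)=e$. Fix a point $y$ and a short pair $(y,z)$. Let $W$ be the locus of $z$ over $\bar y$. It has dimension $e$. Let $k(y)\subset\bar y$ be the algebraic closure of its field of definition over $\C$. Since $z$ is generic over $\C$, we have $\trdeg k(y)\ge n-e$.

Let $(x,y)$ be any short pair. Choose $z$ generic in $W$ over $\bar x\bar y$. By Step~1, $\dist(x,z)\le2ct$. So the locus of $z$ over $\bar x$ has dimension at most $e$. It contains $W$, hence equals $W$, and $k(y)\subset\bar x\cap\bar y$. But $\trdeg(\bar x\cap\bar y)\le n-e$, because $\trdeg(y/\bar x)=e$. Therefore
\[
k(y)=\bar x\cap\bar y
\]
for every short pair $(x,y)$, and this field has transcendence degree $n-e$.

In particular, $k(y)$ does not depend on $z$. It is thus stable under the automorphisms of $\Omega$ that fix $y$. So it is the algebraic closure of $y(F_0)$, where $F_0=y^{-1}(k(y))$ is a subfield of $\C(X)$ that does not depend on $y$. Finally, take a short pair with $\dist(x,y)\le t$. By Step~2, $(fx,fy)$ is short. Since $\overline{fx}=\bar x$ and $\overline{fy}=\bar y$, we get $k(fy)=k(y)$. Hence $f^*F_0\subset F_0$, and $f$ is not primitive.
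\end{proof}

\subsection{Isolated singularities}
The next lemma extends a standard consequence of Nadel vanishing to classes that are not integral. Its proof follows the pattern of Kawamata's rationality theorem.

\begin{lem}\label{lem:isolated}
Let $q\colon Y\to B$ be a morphism of projective varieties, with $Y$ smooth of dimension $e$. Let $\Delta$ be an effective divisor with $\mult_x\Delta\ge e+2$. Assume that $x$ is isolated in the intersection of the non-klt locus of $(Y,\Delta)$ with the fibre of $x$. Then, for every ample divisor $G$ on $Y$, there is an ample divisor $A$ on $B$ with
\[
\eps(K_Y+\Delta+G+q^*A;x)>1 .
\]
\end{lem}

\begin{proof}
Set $D=K_Y+\Delta$ and fix an integral ample divisor $G$. Say that $\delta>0$ is good if $\eps(D+\delta G+q^*A;x)>1$ for some $A$. The good numbers form an open half-line $]\delta_0,\infty[$. We must show that $\delta_0=0$.

Suppose that $\delta_0>0$. Choose $m\ge2$ such that $mD$ is integral and the fractional part of $m\delta_0$ is less than $\delta_0$. There is then an integer $k$ with $(m-1)\delta_0<k\le m\delta_0$. Pick a rational number $\delta$ with $\delta_0<\delta<k/(m-1)$. Since $\delta$ is good, there is an effective divisor
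\[
\Delta'\sim_\Q(m-1)(D+\delta G+q^*A)
\]
with $\mult_x\Delta'\ge m-1$, such that $\Delta+\Delta'$ and $\Delta$ have the same non-klt locus in a punctured neighbourhood of $x$. Indeed, take a small multiple of a general member of a linear system that has $x$ as an isolated base point \cite[\S9.2.C]{Laz}.

The multiplier ideal $\mathcal J$ of $\Delta+\Delta'$ is contained in $\mathfrak m_x^{m+2}$ \cite[Proposition~9.3.2]{Laz}. The integral divisor $M=mD+kG$ is such that $M-K_Y-\Delta-\Delta'$ is $q$-ample. By relative Nadel vanishing, $q_*\O(M)$ surjects onto $q_*(\O(M)\otimes\O_Y/\mathcal J)$. The point $x$ is isolated in its fibre in the scheme defined by $\mathcal J$. By the theorem on formal functions, $q_*\O(M)$ therefore surjects onto $\O(M)/\mathfrak m_x^{m+2}$. So $|M+q^*A'|$ separates $(m+1)$-jets at $x$ for $A'$ sufficiently ample. Thus $k/m$ is good, although $k/m\le\delta_0$.
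\end{proof}

\subsection{An almost invariant adjoint divisor}\label{par:adjoint}
Let $f$ be a primitive twisted map with $1<\lambda(f)\le\Lambda$, and let $c\in\,]\lambda(f),\Lambda+1]$ be rational. We write $a\lesssim b$, for numbers or divisors, if $a\le Cb$ for a constant $C$ that depends only on $n$ and $\Lambda$.

Let $A$ be a big divisor on a model $X$, with $f^*A\le cA$. Let $\K$ be either $K_X$, or $K_X+Z$ for a boundary $Z$ with simple normal crossings. In both cases the ramification formula, or its logarithmic version, gives
\begin{equation}\label{eq:ramif}
(f^{k*}\K)_X\le\K\qquad(k\ge0).
\end{equation}
Since $\lambda(f)>1$, this shows that $\K$ is not big.

\begin{pro}\label{pro:adjoint}
There are a rational number $t>0$ and a nef b-divisor $\alpha$ such that $L=\K+tA$ has the following properties.
\begin{enumerate}
\item $\vol(L)\lesssim1$, and $\eps(L;x)>n+1$ at a very general point.
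\item $\K\le L$, and $\K+c^ktA\le2c^kL$ for all $k\ge0$.
\item $\alpha\le L$, $\alpha^n\ge1$, and $f^{k*}\alpha\le2^{n+2}c^k\alpha$ for all $k\ge0$.
\item If $M$ is a nef b-divisor and $M_X\le sL$, then $M\le2^{n+1}s\alpha$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $\tau\ge0$ be the least number such that $\K+\tau A$ is pseudo-effective. Consider any rational $t>0$ with $t\ge2\tau$. Then $L$ is big, and (2) holds because $\K+tA/2$ is pseudo-effective.

By Fujita approximation \cite[\S11.4]{Laz}, we can write $L$ on some model as the sum of an effective divisor and an ample divisor $\alpha$ with $\alpha^n\ge\vol(L)/2$. For $M$ as in (4), we have $M\le sL$. Hence
\[
n\,(M/s)\cdot\alpha^{n-1}\le(M/s+\alpha)^n\le\vol(2L)\le2^{n+1}\alpha^n,
\]
and \eqref{eq:siu} gives (4). By \eqref{eq:ramif} and (2), we have $(f^{k*}\alpha)_X\le2c^kL$. So (4) gives the last inequality of (3). Proposition~\ref{pro:noncollapse} now shows that $\vol(L)^{1/n}\lesssim\eps(L;x)$ at a very general point.

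It remains to choose $t$. If $\tau=0$, then $\vol(L)$ tends to $0$ with $t$. Suppose that $\tau>0$ and $t\le3\tau$. If $\eps(L;x)>3(n+2)$, we can apply Lemma~\ref{lem:isolated} with $B$ a point and $\Delta\sim_\Q L/3$. Then $K_X+L/3$ is pseudo-effective, hence so is $\K+tA/4$. This contradicts the definition of $\tau$. So $\vol(L)\lesssim1$ for $2\tau\le t\le3\tau$.

In both cases, by continuity of the volume, there is a rational $t\ge2\tau$ with $V\le\vol(L)\le2V$, where $V$ is any large constant depending on $n$ and $\Lambda$. This gives (1) and $\alpha^n\ge1$.
\end{proof}

\section{Jets and Picard numbers}\label{sec:picard}

This section proves Theorem~D. Here the implicit constants depend only on $n$ and $V$. The auxiliary integers $m$, $m'$ and $\nu$ depend on $X$, but they disappear from all estimates.

Set $\eta=1/(5n+5)$. Fix a rational number $\theta>0$ with $12\,(n-1)!\,\theta<\eta^{n-1}$, and set $\delta=\theta^n$. Let $m$ be large and divisible, so that $|mL|$ separates $m$-jets at some point. Put
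\[
j=\theta m,\qquad a=\eta j,\qquad r=\binom{n+m}{n}\le2m^n .
\]
Recall that the bundle $J^i(\mathcal L)$ of $i$-jets of a line bundle $\mathcal L$ has determinant $\binom{n+i}{n}\big(\mathcal L+\frac{i}{n+1}K_X\big)$.

\subsection{The Wronskian}
Choose $r$ sections of $mL$ whose $m$-jets are independent at some point. Their Wronskian $w$ is a non-zero section of $\det J^m(mL)\le2rmL$. Define the open set
\[
U=\{x\in X\mid\mult_xw<\delta rm/2\},
\]
and let $Z_0$ be the union of the prime divisors contained in $X\setminus U$. Then $Z_0\le(4/\delta)L$.

\begin{lem}\label{lem:small}
Let $x\in U$, and let $W\subset H^0(mL)$ be a subspace of codimension at most $j^n$. There is no curve through $x$ along which all the sections in $W$ have multiplicity at least $a$.
\end{lem}

\begin{proof}
Let $e_i$ be the codimension of the image of the span of our $r$ sections in $\O_x/\mathfrak m_x^{i+1}$. It increases with $i$. Choose a basis $(s_l)$ of this span adapted to the order of vanishing at $x$. Expanding the determinant, we get
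\[
\mult_xw\ge\sum_l\ord_x(s_l)-\sum_{I\in\mathbf N^n,\ |I|\le m}|I|\ge\sum_{i=0}^me_i .
\]
Hence $e_{m/2}<\delta r$. So the image of $W$ in $\O_x/\mathfrak m_x^{m/2+1}$ has codimension at most $\delta r+j^n\le3\theta^nm^n$.

Suppose that there is a curve as in the statement. Blow up $x$, and choose a point of the exceptional divisor $\P^{n-1}$ on the strict transform of the curve. The leading form at $x$ of every section in $W$ has multiplicity at least $a$ at this point. This imposes at least $a^{n-1}/(n-1)!$ conditions in each degree between $m/4$ and $m/2$. So the codimension above is at least $(\eta\theta)^{n-1}m^n/(4(n-1)!)$. This contradicts the choice of $\theta$.
\end{proof}

\subsection{Jets at two points}
We shall separate the jets at a point of $U$ from the jets at any second point, including limits in which the second point leaves $U$.

\begin{lem}\label{lem:twopoints}
There are a divisor $L'\lesssim L$, an even integer $m'$, and a model $X'\to X$, isomorphic over $U$, with the following properties. Set $H^0=H^0(X,m'L')$ and $i=m'/2-1$.
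\begin{enumerate}
\item $H^0$ separates $m'$-jets at each point of $U$.
\item The quotient $H^0\otimes\O_U\to J^i(m'L')|_U$ extends to a locally free quotient $H^0\otimes\O_{X'}\to Q$.
\item The map $H^0\to Q_x\oplus Q_y$ is onto for all $x\in U$ and $y\in X'\setminus\{x\}$.
\end{enumerate}
\end{lem}

\begin{proof}
To a general point $y\in X$, associate the space of sections of $mL$ that vanish to order at least $j$ at $y$. Let $B\to X$ be a model on which this rational map to a Grassmannian is a morphism. We get a subbundle $\mathcal M\subset H^0(mL)\otimes\O_B$ of corank at most $j^n$. Let $\Gamma\subset X\times B$ be the graph of $B\to X$. Let $Y$ be the blow-up of $\Gamma$, with exceptional divisor $E$ and projection $q\colon Y\to B$.

Fix $(x,y)\in(U\times B)\setminus\Gamma$. After a twist by an ample divisor of $B$, the bundle $\mathcal M$ is globally generated. Its sections define a linear system on $X\times B$. This system has multiplicity at least $j$ along $\Gamma$, and its restriction to $X\times\{y\}$ is $\mathcal M_y$. Multiply it by the sections of $mL$ that vanish to order at least $j$ at $x$, pull it back to $Y$, and subtract $jE$.

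The new system has multiplicity at least $j$ at $(x,y)$. Apply Lemma~\ref{lem:small} to each of the two factors: the multiplicity is less than $2a$ at the other points of $q^{-1}(y)$ near $(x,y)$. Let $\Delta$ be a general member, multiplied by $(2n+2)/j$. Since $2a(2n+2)/j<1$, the divisor $\Delta$ satisfies the hypotheses of Lemma~\ref{lem:isolated}. Modulo divisors coming from $B$,
\[
K_Y+\Delta\sim_\Q K_X+\tfrac{4(n+1)}{\theta}L-(n+3)E .
\]
Fix an ample divisor $H\le L$ on $X$, and set $L'=K_X+\frac{4(n+1)}{\theta}L+H$. Apply Lemma~\ref{lem:isolated} with an ample divisor $G$ of the form $H+q^*A_0-\epsilon E$. Since $(x,y)\notin E$, we obtain
\[
\eps\big(L'-E+q^*A;(x,y)\big)>1\quad\text{for some }A.
\]

Consider the sheaf $\mathcal E=q_*\O_Y(m'(L'-E))\subset H^0(m'L')\otimes\O_B$. We have shown that, for suitable $m'$, the image of the fibre of $\mathcal E$ at $y$ in $H^0(m'L')$ separates $m'$-jets at $x$. This condition is open in $(x,y)$, and it passes to the multiples of $m'$. By noetherianity, one even integer $m'$ works for all $(x,y)\in(U\times B)\setminus\Gamma$. This gives (1).

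To get (2), resolve the resulting map from $U$ to a Grassmannian. On a model that dominates $B$ and $X'$, the map $\mathcal E\to Q$ vanishes at the generic point, hence everywhere. So, for each $y\in X'$, the kernel of $H^0\to Q_y$ contains the image of a fibre of $\mathcal E$ at a point of $B$ that has the same image in $X$ as $y$. This gives (3).
\end{proof}

Subscripts $1$ and $2$ will denote pull-backs by the two projections of a product.

\begin{pro}\label{pro:beta}
There is a nef divisor $\omega$ on $X'$ with $\omega_X\lesssim L$ and the following property. For some $\kappa\geq 1$, the divisor $\kappa\omega$ is integral, and a linear system in $|\kappa(\omega_1+\omega_2)|$ has base ideal $\mathcal I^\kappa$ on $U\times X'$, where $\mathcal I$ is the ideal of the diagonal.
\end{pro}

\begin{proof}
Let $r'$ be the rank of $Q$. The maximal minors of $H^0\otimes\O\to Q_1\oplus Q_2$ form a linear system in $|\det Q_1+\det Q_2|$. Its base ideal is the Fitting ideal of the cokernel. By Lemma~\ref{lem:twopoints}, the cokernel vanishes on $U\times X'$ outside the diagonal.

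Near a point of the diagonal of $U$, use local coordinates, and set $u=y-x$. Since $H^0$ separates $(2i+1)$-jets, Nakayama's lemma shows that the cokernel is obtained by extension of scalars from the $\C[u]$-module
\[
\C[u,z]\big/\big((z)^{i+1}+(z-u)^{i+1}\big),\qquad u,z\in\C^n .
\]
The Fitting ideal of this module is invariant under $\mathrm{GL}_n(\C)$. So it is a power $(u)^\kappa$ of the maximal ideal. The integer $\kappa$ is the length of the restriction of the module to a line $u=tu_0$. This restriction surjects onto $\C[t,z]/(t,z)^{i+1}$. Hence
\[
\kappa\ge\binom{n+1+i}{n+1}\ge\frac{r'm'}{2n+2}.
\]
Set $\omega=\kappa^{-1}\det Q$. In codimension one on $X$, the bundle $Q$ is a subsheaf of $J^i(m'L')$ of full rank. So $(\det Q)_X\lesssim r'm'L$, and $\omega_X\lesssim L$.
\end{proof}

\begin{proof}[Proof of Assertion (2) of Theorem~D]
Take the leading terms along the diagonal of the sections given by Proposition~\ref{pro:beta}. They show that $\mathrm{Sym}^\kappa\Omega_X^1\otimes\O(2\kappa\omega_X)$ is generated over $U$ by global sections. So the $\Q$-twisted bundle $\Omega^p_X\langle2p\omega_X\rangle$ is nef on every curve that meets $U$. On such a curve, the degree of an invertible subsheaf is at most the degree of the whole bundle. The determinant of this bundle is a non-negative combination of $K_X$ and $\omega_X$ with bounded coefficients. Thus $\mathcal F\cdot C\lesssim L\cdot C$ for the general member $C$ of any covering family of curves. By \cite{BDPP}, $\mathcal F\lesssim L$.
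\end{proof}

\subsection{A fourfold}
Adding a small ample divisor, we may assume that $\omega$ is ample. Let $S\subset X'$ be the intersection of $n-2$ general members of $|\nu\omega|$, with $\nu$ large and divisible. Blow up the diagonal copy of $S$ in $S\times X'$, and call $E$ the exceptional divisor. By Proposition~\ref{pro:beta}, the class $\omega_1+\omega_2-E$ has no stable base point over $S\cap U$.

Call a divisor {\sl vertical} if it lies over $S\setminus U$. Resolve the base locus by blowing up over $S\setminus U$. We obtain a smooth variety $Y$ and an effective vertical divisor $\Phi_1$ such that $\omega_1+\omega_2-E-\Phi_1$ is nef. There is also an ample class $\omega_1+\omega_2-\epsilon E-\Phi_2$, with $\epsilon>0$ small and $\Phi_2$ effective and vertical. Add these two classes and rescale $\omega$ by the factor $2/(1+\epsilon)$. We get an {\sl ample} class
\[
\beta=\omega_1+\omega_2-E-\Phi,\qquad\Phi\ge0\text{ vertical.}
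\]
On a general fibre of $Y\to S$, we have $\beta^n=\omega^n-1$. So $1\le\omega^n\le\vol(\omega_X)\lesssim1$.

Let $W\subset Y$ be the intersection of $n-2$ general very ample divisors proportional to $\beta$. It is a smooth fourfold, and $H^2(W,\R)=H^2(Y,\R)$ by the Lefschetz theorem. This space is spanned by classes coming from $S\times X'$, by $E$, and by vertical divisors. For $v$ in this space, let $e(v)$ be the coefficient of $-E$ in the restriction of $v$ to a general fibre of $Y\to S$. Normalize the intersection product of $W$ by
\[
\langle\xi\rangle=\nu^{2-n}\int_Y\xi\,\beta^{n-2}.
\]
The classes $\omega_1$, $\omega_2$, $\beta$ are nef, and $\beta\le\omega_1+\omega_2$. So all products of four of them are $\lesssim1$. A computation on a general fibre gives
\begin{equation}\label{eq:fibre}
\langle\omega_1^2\omega_2^2\rangle=\langle\omega_1^2\omega_2\beta\rangle=(\omega^n)^2\ge1,
\qquad
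\langle v\,\omega_1^2(\beta-\omega_2)\rangle=-\omega^n\,e(v).
\end{equation}

For a rational number $0<s\le1$, consider the ample class $h=\omega_1+\omega_2+s\beta$. The Hodge norm on $H^{1,1}(W,\R)$ is given by
\[
\|v\|^2=2\langle vh^3\rangle^2/\langle h^4\rangle-\langle v^2h^2\rangle .
\]

\begin{lem}\label{lem:norms}
If $\|v\|=1$, then $|e(v)|\lesssim1$ and $|\langle v\beta^2h\rangle|\lesssim s^{-1/2}$, uniformly in $s$.
\end{lem}

\begin{proof}
Below, $a$, $b$, $c$ denote non-negative combinations of $\omega_1$, $\omega_2$, $\beta$ with bounded coefficients. By the Hodge index theorem, the form $q(u,u')=\langle uu'ab\rangle$ has at most one positive eigenvalue. Assume that $1\lesssim q(h,h)$ and $|q(v,h)|\lesssim1$. Project to $h^\perp$ and apply the Cauchy--Schwarz inequality. We get
\begin{equation}\label{eq:lorentz}
q(v,v)\lesssim1\qquad\text{and}\qquad|q(v,c)|\lesssim1+|q(v,v)|^{1/2}.
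\end{equation}

Let $\mathcal K$ be the set of combinations of $\omega_1$, $\omega_2$, $s\beta$ with coefficients in $[1/3,2/3]$. It is stable under $a\mapsto h-a$. Let $a,b\in\mathcal K$. We apply \eqref{eq:lorentz} three times.
\begin{itemize}
\item With the pair $(h,h)$, we get $|\langle vch^2\rangle|\lesssim1$.
\item With $(h,a)$ and $(h,h-a)$, we get upper bounds for $\langle v^2ha\rangle$ and $\langle v^2h(h-a)\rangle$. Their sum $\langle v^2h^2\rangle$ is bounded. So $|\langle v^2ha\rangle|\lesssim1$, and then $|\langle vcha\rangle|\lesssim1$.
\item With $(a,b)$ and $(a,h-b)$, we get in the same way $|\langle v^2ab\rangle|\lesssim1$ and $|\langle vcab\rangle|\lesssim1$.
\end{itemize}
By linearity, these bounds also hold for $a,b\in\{\omega_1,\omega_2,s\beta\}$. Now \eqref{eq:fibre} gives $|e(v)|\lesssim1$.

Finally, take the pair $(h,\beta)$. We have $q(h,h)\ge1$ by \eqref{eq:fibre}, $|q(v,h)|\lesssim1$, and $|q(v,v)|\lesssim1/s$. So $|q(v,\beta)|\lesssim s^{-1/2}$.
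\end{proof}

\subsection{End of the proof of Theorem~D}
The form $(t,t')\mapsto t\cdot t'\cdot\omega^{n-2}$ is non-degenerate on $N^1(X')$. Consider the orthogonal complement of $\omega$ and of all prime divisors contained in $X'\setminus U$. Its dimension $\rho$ is at least $\dim N^1(X)/\langle Z_0\rangle-1$. The form is negative definite on it. Choose a basis $t_1,\dots,t_\rho$ with $t_i\cdot t_j\cdot\omega^{n-2}=-\delta_{ij}$, and set
\[
T=\sum_{i=1}^\rho p_1^*t_i\cdot p_2^*t_i\ \in H^{2,2}(Y,\R),
\]
where $p_1$ and $p_2$ are the projections to $S$ and $X'$.

By Bertini's theorem, each curve in $S\setminus U$ is the full intersection of $S$ with a prime divisor contained in $X'\setminus U$. So the $t_i$ have degree zero on these curves, and the product of $T$ with any vertical divisor vanishes. We also have $T\omega_1=0$ and $T\omega_2^{n-1}=0$. In products with $T$, we may therefore replace $\beta$ by $\omega_2-E$.

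The push-forward of $(-E)^l$ to $S\times X'$ is zero for $0<l<n$. For $l=n$ it is minus the diagonal, on which $T$ has degree $-\nu^{n-2}\rho$. It follows that, for all $v\in H^{1,1}(W,\R)$,
\begin{equation}\label{eq:T}
\langle T^2\rangle=\rho,\qquad\langle T\omega_1v\rangle=\langle T\omega_2v\rangle=0,\qquad\langle T\beta v\rangle=\rho\,e(v).
\end{equation}

Write $\xi\in H^{2,2}(W,\R)$ as $\xi_0+hu$, with $h\xi_0=0$. By the Hodge--Riemann relations, $|\xi|^2=\langle\xi_0^2\rangle+\|u\|^2$ defines a norm, and $|\langle\xi\xi'\rangle|\le|\xi|\,|\xi'|$. Moreover,
\[
|\xi|^2\le\langle\xi^2\rangle+2\|u\|^2,\qquad\|u\|=\sup_{\|v\|=1}\langle\xi hv\rangle .
\]
Lemma~\ref{lem:norms} and \eqref{eq:T} give $|T|^2\lesssim\rho+s^2\rho^2$ and $|\beta^2|^2\lesssim1/s$. Since $e(\beta)=1$,
\[
\rho^2=\langle T\beta^2\rangle^2\lesssim\rho/s+s\rho^2 .
\]
Choosing for $s$ a small constant, we get $\rho\lesssim1$. This proves Theorem~D. \qed

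\section{Models of bounded degree}\label{sec:bounded}

We prove Theorem~C for all primitive {\sl twisted} maps. It is enough to consider rational numbers $c\in\,]\lambda(f),\Lambda+1]$. We keep the notation of \S~\ref{par:adjoint}.

\subsection{One pencil is enough}

\begin{lem}\label{lem:pencil}
Let $L$ be given by Proposition~\ref{pro:adjoint}. If a non-constant function $\varphi$ satisfies $(M_\varphi)_X\lesssim L$, then Assertion (1) of Theorem~C holds for $c$.
\end{lem}

\begin{proof}
By Proposition~\ref{pro:adjoint}, $M=\sum_{k<n}f^{k*}M_\varphi$ satisfies $M\lesssim\alpha$. By \eqref{eq:indep}, $M$ is the pull-back of $\O(1,\dots,1)$ by a generically finite morphism from a model $Y$ to $(\P^1)^n$. So its Seshadri constant at a general point is at least $1$, and $|K_Y+(2n+1)M|$ defines a birational map \cite[\S5.1]{Laz}.

Let $H$ be the free part of this linear system. Then $H_X\lesssim L$, so $H\lesssim\alpha$ and $1\le H^n\lesssim1$. By \eqref{eq:siu}, $\alpha\lesssim H$. Hence $f^{k*}H\lesssim c^kH$. The image of the birational map has degree $H^n$, and it spans a projective space of dimension less than $H^n+n$.
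\end{proof}

\subsection{Big boundaries}
Assume that $f$ has a big boundary $Z$. Apply \eqref{eq:resolvent} with $H=Z$. The b-divisor $A$ is effective and at the boundary. After passing to a higher model, we may assume that $Z$ has simple normal crossings and that $A$ is supported on $Z$.

Apply Proposition~\ref{pro:adjoint} with $\K=K_X+Z$. The integral divisor $D=\K+\lceil tA\rceil$ is the sum of $L$ and of an effective divisor bounded by $Z$. So $\eps(D;x)>n+1$ at a very general point, and $|K_X+D|$ contains a pencil. Since $K_X+D\le\K+L\le2L$, Lemma~\ref{lem:pencil} gives Assertion (1).

\subsection{Counting small divisors}\label{par:krasnov}
Assume now that no boundary of $f$ is big. Take $A$ as in \eqref{eq:resolvent}, with $H$ ample, and apply Proposition~\ref{pro:adjoint} with $\K=K_X$. Theorem~D provides $Z_0$ and an integer $N_0\lesssim1$.

The {\bf size} of a prime divisor $D\subset X$ is the least $s$ such that $D\le sL$. Set $b_j=(2c)^jN_0$ and $b=b_{N_0+n+1}$. The components of $Z_0$ have size at most $b_0$.

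\smallskip\noindent{\bf First case.--} {\sl At least $N_0+n+1$ prime divisors outside $Z_0$ have size at most $b$.}

Let $D$ be the sum of $Z_0$ and of $N_0+n+1$ of them, so that $D\lesssim L$. By Theorem~D, there are $n+1$ linearly independent, numerically trivial divisors supported on $D$. Each has class zero in $H^1(X,\Omega^1_X)$, hence is the residue of a logarithmic $1$-form with poles on $D$. We obtain $n+1$ forms that are independent over $\C$, but dependent over $\C(X)$.

Choose a minimal relation $\eta_0=\varphi_1\eta_1+\dots+\varphi_p\eta_p$ among them. One of the coefficients, say $\varphi_1$, is not constant. The sections
\[
\eta_1\wedge\eta_2\wedge\dots\wedge\eta_p\qquad\text{and}\qquad\eta_0\wedge\eta_2\wedge\dots\wedge\eta_p
\]
of $\Omega^p_X(pD)$ are non-zero, and their ratio is $\varphi_1$. They lie in a common invertible subsheaf $\mathcal F$. By Assertion (2) of Theorem~D, $(M_{\varphi_1})_X\le\mathcal F\lesssim L$. So Lemma~\ref{lem:pencil} applies.

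\smallskip\noindent{\bf Second case.--} {\sl At most $N_0+n$ prime divisors outside $Z_0$ have size at most $b$.}

Then, for some $j\le N_0+n$, no prime divisor has size in $]b_j,2cb_j]$. Let $Z$ be the sum of the finitely many prime divisors of size at most $b_j$. It contains $Z_0$. We claim that it is a boundary.

Let $D$ be a prime divisor. If $f$ contracts $D$, then $D$ lies in the ramification divisor. So
\[
D\le D+(f^*L)_X\le K_X+ctA\le2cL .
\]
If $f$ maps $D$ onto a component $D'$ of $Z$, then $D\le(f^*D')_X\le b_j(f^*L)_X\le2cb_jL$. In both cases $D$ has size at most $2cb_j$, so $D\subset Z$. This proves the claim, and Assertion (2) holds.

\smallskip
If the second case occurs for some $c$, we get Assertion (2). Otherwise we get Assertion (1). Theorem~C is proved. \qed

\section{Maps with a boundary}\label{sec:boundary}

\begin{thm}\label{thm:finite}
Given $n\ge2$ and $\Lambda$, there is a finite set of algebraic numbers with the following property. Let $f$ be a primitive twisted map in dimension $n$, with $1<\lambda(f)\le\Lambda$, that satisfies Assertion (2) of Theorem~C. Then $\lambda(f)$ lies in this set in each of the following cases:
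\begin{enumerate}
\item $f$ is of type (a) or (b);
\item $\lambda_2(f)<\lambda(f)^2$;
\item $\lambda_{n-1}(f)=\lambda(f)^{n-1}$.
\end{enumerate}
\end{thm}

Write $\lambda=\lambda(f)$. Fix an ample integral divisor $H$ on $X$, and set $d_k=f^{k*}H\cdot H^{n-1}$. Let $P\in\Z[t]$ be the characteristic polynomial of $f^*$ on $N^1(X)/\langle Z\rangle$. It is monic, of degree at most $N$, and its roots have modulus at most $\lambda$. So there are only finitely many possibilities for $P$. By the Cayley--Hamilton theorem,
\begin{equation}\label{eq:CH}
P(f^*)H\ \text{ is numerically equivalent to a b-divisor at the boundary.}
\end{equation}

\subsection{Types (a) and (b)}\label{par:tame}
We show that $f^{k*}D\cdot H^{n-1}$ is bounded for every b-divisor $D$ at the boundary. Granting this, \eqref{eq:CH} shows that $\sum d_kz^k$ is meromorphic in the unit disk, with poles only at inverses of roots of $P$. Its coefficients are positive, and its radius of convergence is $1/\lambda$. By Pringsheim's theorem, $P(\lambda)=0$.

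After passing to a higher model, we may assume that $D$ is a component of $Z$.

Suppose that $f$ is an automorphism of a normal projective variety $X_0$, which we may assume to be dominated by $X$. Then $f^k$ permutes the prime divisors of $X_0$ and is unramified along them. So the trace of $f^{k*}D$ on $X_0$ is reduced and supported on the image of $Z$. Its degree is bounded.

Suppose that $f$ is a factor of a map $f'$ of a smooth non-uniruled variety $X'$, through a morphism $\pi\colon X'\to X$. By \cite{BDPP}, $K_{X'}$ is pseudo-effective. So the ramification divisor $R_k$ of $f'^k$ on $X'$ satisfies $R_k\le K_{X'}$. Choose $\epsilon>0$ such that $(X',\epsilon\pi^*D)$ is log canonical. The coefficient of $\epsilon f'^{k*}\pi^*D$ along a prime divisor of $X'$ is then at most $1$ plus the coefficient of $R_k$. Since $f^{k*}D$ is at the boundary, this coefficient vanishes unless the prime divisor is mapped into $Z$ or to codimension at least two. There are finitely many such prime divisors. So the effective b-divisor $\pi^*f^{k*}D$ has bounded degree, and so has $f^{k*}D$.

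\subsection{The case $\lambda_2<\lambda^2$}\label{par:nonresonant}
We may assume that $P(\lambda)\ne0$ and that $f$ is not of type (b).

\smallskip\noindent{\bf Step 1.--} {\sl On every model, the components of the boundary are numerically independent.}

The functions whose differential lies in the $\C(X)$-span of the regular $1$-forms constitute an invariant subfield. It contains the function field of the Albanese image. If the irregularity of $X$ were positive, primitivity would force the regular $1$-forms to span $\Omega^1_X$ generically. Then $K_X$ would be effective, and $f$ would be of type (b).

So the irregularity vanishes. A numerical relation would then give a non-constant function $\varphi$ such that $M_\varphi$ is at the boundary. By \eqref{eq:indep}, $\sum_{k<n}f^{k*}M_\varphi$ would be big, and so would $Z$. This is excluded.

\smallskip\noindent{\bf Step 2.--} Choose a non-principal ultrafilter along which $d_{k+1}/d_k$ tends to a number $\kappa\ge\lambda$. All limits will be taken along it. For a b-divisor $D$ and a model $Y$ above $X$, set
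\[
\ell(D)=\lim d_k^{-1}\,f^{k*}D\cdot H^{n-1},\qquad\Theta_Y=\lim d_k^{-1}(f^{k*}H)_Y\in N^1(Y).
\]
We claim that
\begin{equation}\label{eq:rankone}
\lim d_k^{-1}(f^{k*}D)_Y=\ell(D)\,\Theta_Y\qquad\text{and}\qquad\ell(f^*D)=\lambda\,\ell(D).
\end{equation}

We may assume that $D$ is nef. Let $G$ be ample on $Y$, and set $q(u,v)=u\cdot v\cdot G^{n-2}$. Put $a_k=f^{k*}D/d_k$ and $b_k=f^{k*}H/d_k$. Since $\lambda_2<\lambda^2$, the numbers $q(a_k,a_k)$, $q(a_k,b_k)$ and $q(b_k,b_k)$ tend to $0$. So $u_k=q(b_k,G)a_k-q(a_k,G)b_k$ satisfies $q(u_k,G)=0$ and $q(u_k,u_k)\to0$. By the Hodge index theorem and the Cauchy--Schwarz inequality, $q(u_k,v)\to0$ for every $v\in N^1(Y)$. Thus the trace of $u_k$ tends to $0$. Since $q(b_k,G)$ is bounded away from $0$, the limit of $(a_k)_Y$ is a multiple of $\Theta_Y$. Intersecting with $H^{n-1}$, we get the first equality.

Apply it to $f^*D$ on a model that resolves $f$, and intersect with $(f^*H)^{n-1}$. This gives
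\[
\lambda_n(f)\,\ell(D)=\ell(f^*D)\;\Theta_Y\cdot(f^*H)^{n-1}.
\]
So $\ell\circ f^*$ is a multiple of $\ell$, and the factor is $\ell(f^*H)=\kappa$. Finally, $\kappa^j=\ell(f^{j*}H)\le\|f^j\|$ for all $j$. Hence $\kappa=\lambda$, and \eqref{eq:rankone} is proved.

\smallskip\noindent{\bf Step 3.--} We have $\ell(P(f^*)H)=P(\lambda)\ne0$. By \eqref{eq:CH}, after passing to a higher model, some component $D$ of $Z$ satisfies $\ell(D)>0$. Then \eqref{eq:rankone} shows that $\Theta_X$ is a non-zero element of $\langle Z\rangle$. Choose a component $Z_1$ of $Z$ whose coefficient $\vartheta$ in $\Theta_X$ is non-zero, and consider the valuations $v_k=\ord_{Z_1}\circ f^{k*}$. By Step~1,
\begin{equation}\label{eq:valuation}
\lim d_k^{-1}\,v_k(D')=\vartheta\,\ell(D')\quad\text{for every b-divisor $D'$ at the boundary.}
\end{equation}

Take a model on which $D,f^*D,\dots,f^{n*}D$ are divisors and on which the boundary has simple normal crossings. The centre of $v_k$ lies in at most $n$ components, and their set is constant along the ultrafilter. By \eqref{eq:valuation}, $\ell$ vanishes on all the other components. So the $n+1$ numbers $\lambda^j\ell(D)$, $0\le j\le n$, lie in a $\Q$-vector space of dimension at most $n$. Thus {\sl $\lambda$ is algebraic of degree at most $n$.}

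\smallskip\noindent{\bf Step 4.--} It remains to bound the height of $\lambda$. Take $H'$ such that $H'$ and $H'-D$ are very ample. Choose sections $s_0$ and $s_1$ of $H'$, with divisors $G_0$ and $D+G_1$, such that $G_0$ and $G_1$ contain none of the countably many centres of the $v_k$. Set $b=\lfloor\lambda^n\rfloor$. For $a\in\{0,\dots,b\}^p$, consider
\[
s_a=\prod_{j<p}f^{j*}\big(s_1^{a_j}s_0^{b-a_j}\big),\qquad\text{a section of }\ M=b\sum_{j<p}f^{j*}H' .
\]
By \eqref{eq:rankone} and \eqref{eq:valuation}, $\lim d_k^{-1}v_k(s_a)=\vartheta\,\ell(D)\sum_ja_j\lambda^j$.

If the sums $\sum a_j\lambda^j$ are pairwise distinct, some $v_k$ takes distinct values on the $s_a$. These sections are then linearly independent. Since $M$ is free and big,
\[
(b+1)^p\le h^0(M)\le M^n+n\le\lambda^{np}e^{o(p)} .
\]
This fails for large $p$. So $\lambda$ is a root of a non-zero polynomial with integer coefficients in $[-b,b]$. Its minimal polynomial over $\Z$ therefore has leading coefficient at most $\Lambda^n$, and roots of modulus at most $\Lambda^n+1$. Together with Step~3, this leaves finitely many possibilities for $\lambda$.

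\subsection{The case $\lambda_{n-1}=\lambda^{n-1}$}\label{par:resonant}
Since $Z$ is not big, $\langle Z\rangle$ contains no big class. So the linear forms on $N^1(X)/\langle Z\rangle$ that are non-negative on pseudo-effective classes form a non-zero, closed, salient convex cone. Its non-zero elements are positive on big classes, and it is preserved by composition with $f^*$. By the Perron--Frobenius theorem, it contains a form $\gamma$ with
\[
\gamma(H)=1,\qquad\gamma\circ f^*=a\gamma,
\]
where $a\in\,]0,\lambda]$ is a root of $P$. Set $\mu=\lambda_n(f)/\lambda^{n-1}$. We show that $a=\lambda$ or $a=\mu$. Since $\lambda_n(f)$ is an integer at most $\Lambda^n$, this will finish the proof of Theorem~\ref{thm:finite}.

Write $H_1=f^{k*}H$ and $H_2=f^{2k*}H$. All estimates below hold up to factors $e^{o(k)}$. By \eqref{eq:siu}, $H\le\mu^{-k}H_1$. Applying $\gamma$, we get $a\ge\mu$.

Suppose that $\mu<a<\lambda$, and set $G=a^{-k}H_2+a^kH$. Then
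\[
G^n\ge a^{k(2-n)}\,H_2^{n-1}\cdot H=a^{k(2-n)}\lambda^{2k(n-1)} .
\]
Up to binomial coefficients, $H_1\cdot G^{n-1}$ is the sum of the terms
\[
T_j=a^{k(n-1-2j)}\,H_1\cdot H_2^j\cdot H^{n-1-j},\qquad0\le j\le n-1 .
\]
For $j\le n-2$, the inequalities $H_1\le\lambda^kH$ and $H_2\le\lambda^{2k}H$ give $T_j/G^n\le(a/\lambda)^{k(2n-3-2j)}$. For $j=n-1$, we have $H_1\cdot H_2^{n-1}=\lambda_n(f)^k\lambda^{k(n-1)}$, so $T_{n-1}/G^n\le(\mu/a)^k$. All these ratios tend to $0$ exponentially fast. By \eqref{eq:siu}, $3H_1\le G$ for large $k$. But $\gamma(H_1)=a^k$ and $\gamma(G)=2a^k$, a contradiction. \qed

\section{Decreasing sequences}\label{sec:dcc}

\subsection{Difference equations}
Twisted maps of bounded degree do not form an algebraic family, because $\sigma$ varies. We replace the noetherianity of the Zariski topology by the basis theorem of Ritt and Raudenbush (see \cite{RR} and \cite[Chapter~3]{Cohn}). It asserts the following.

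\smallskip
{\sl Let $y$ be a finite tuple of unknowns. Every system of polynomial equations in $y,\sigma y,\sigma^2y,\dots$ with rational coefficients contains a finite subsystem that has the same solutions in every field of characteristic zero endowed with an automorphism~$\sigma$.}

\begin{pro}\label{pro:dcc}
Fix $n$ and $N$. The set of numbers $\lambda(f)$, where $f$ runs over the twisted maps in dimension $n$ that satisfy Assertion (1) of Theorem~C, is well ordered.
\end{pro}

\begin{proof}
Let $f$ be a twisted map of $X'\subset\P^N$. Let $x^{(0)}\in\P^N(\C(X'))$ be the generic point of $X'$, and set $x^{(j)}=f^{j*}x^{(0)}$. Let $\Gamma\subset\P^N\times\P^N$ be the locus of $(x^{(0)},x^{(1)})$ over $\C$. The locus of $(x^{(j)},x^{(j+1)})$ is then the conjugate $\sigma^j\Gamma$. Let $W_k\subset(\P^N)^{k+1}$ be the locus of $(x^{(0)},\dots,x^{(k)})$, and let $h_0,\dots,h_k$ be the hyperplane classes of the factors. If $X'$ is a model given by Assertion (1) for the number $c$, then $W=W_k$ satisfies
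\begin{equation}\label{eq:multidegree}
h_0^n\cdot W\ge1,\qquad h_{j_1}\cdots h_{j_n}\cdot W\le N^{n+1}c^{j_1+\dots+j_n}\quad\text{for all }j_1,\dots,j_n .
\end{equation}

Consider the $k$-tuples $(\Gamma_0,\dots,\Gamma_{k-1})$ of effective $n$-cycles of $\P^N\times\P^N$, of some fixed degree, with the following property: there is an effective $n$-cycle $W$ that satisfies \eqref{eq:multidegree} and whose support projects into the support of $\Gamma_j$ in the factors $j$ and $j+1$, for every $j$. Chow varieties are projective and defined over $\Q$. So these tuples form a closed set $\mathcal C_k(c)$ that is defined over $\Q$. It increases with $c$. The conditions
\[
(\Gamma,\sigma\Gamma,\dots,\sigma^{k-1}\Gamma)\in\mathcal C_k(c)\qquad(k\ge1)
\]
form a system $\Sigma(c)$ of difference equations in the Chow coordinates of $\Gamma$.

Suppose that the cycle $\Gamma$ of a twisted map $f$ satisfies $\Sigma(c)$. We claim that $\lambda(f)\le c$. Indeed, each cycle $W$ as above has a component with $h_0^n>0$. Let $(w_0,\dots,w_k)$ be its generic point. Then $(w_0,w_1)$ is a generic point of $\Gamma$, so $w_1$ has transcendence degree $n$. Hence $(w_1,w_2)$ is a generic point of $\sigma\Gamma$, and so on. At each step, $w_{j+1}$ is the same rational function of $w_j$ as $x^{(j+1)}$ is of $x^{(j)}$. So this component is $W_k$. Therefore $f^{k*}H\cdot H^{n-1}\le N^{n+1}c^k$ for all $k$, which proves the claim.

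Now let $(f_i)$ be a sequence as in the statement, with $\lambda(f_i)$ strictly decreasing. Choose numbers $c_i$ with $\lambda(f_i)<c_i<\lambda(f_{i-1})$, and models of $f_i$ given by Assertion (1) for $c_i$. The cycles $\Gamma$ have bounded degree; passing to a subsequence, we may assume that it is constant. The $i$-th cycle satisfies $\Sigma(c_l)$ for all $l\le i$, but it does not satisfy $\Sigma(c_{i+1})$. So the union of the systems $\Sigma(c_i)$ is not equivalent to a finite subsystem. This contradicts the basis theorem.
\end{proof}

\subsection{Proof of Theorems A and B}
It suffices to consider the values in $]1,\Lambda]$ for a fixed $\Lambda$. A finite union of well ordered sets is well ordered. By Lemma~\ref{lem:reduction}, we may therefore work with primitive twisted maps of a fixed dimension $n$. For $n=1$, the dynamical degrees are integers.

Let $n\ge2$. By Theorem~C, in the twisted form proved in Section~\ref{sec:bounded}, each map satisfies Assertion (1) or Assertion (2). The maps of the first kind give a well ordered set, by Proposition~\ref{pro:dcc}. Those of the second kind give a finite set in the three cases of Theorem~\ref{thm:finite}.

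Cases (1) and (2) of that theorem yield Theorem~B. If $n=2$, case (3) always holds. If $n=3$, then $\lambda_2\le\lambda^2$ by log-concavity, so case (2) or case (3) holds. This yields Theorem~A, and it also justifies Remark~\ref{rem:open}. \qed

\subsection{Proof of Corollary~\ref{cor:allp}}
Let $f$ be a dominant endomorphism of an affine variety $X_0$. Suppose that it has a boundary $Z$. We may assume that the model dominates a projective closure of $X_0$. Adding to $Z$ the divisors that lie over the hyperplane at infinity, we get a big boundary. So none of the maps in the corollary satisfies Assertion (2) of Theorem~C.

We may assume that $1\le p\le n-1$ and $\lambda(f)>1$, since $\lambda_p(f)$ is an integer otherwise. By log-concavity, $\lambda_p(f)\ge\lambda(f)^{(n-p)/(n-1)}$. Along a decreasing sequence of values of $\lambda_p$, the first dynamical degree is thus bounded. By Theorem~C, the maps have models whose graphs are of bounded degree in a fixed $\P^N\times\P^N$. These models belong to finitely many flat families of dominant rational self-maps, over integral noetherian bases.

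Xie proves that $\lambda_p$ is lower semi-continuous for the Zariski topology in such a family \cite{Xie}. The sets $\{\lambda_p\le t\}$ are therefore closed, and a decreasing chain of them is stationary. \qed

\end{document}
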